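# A contractible smooth affine variety with a nontrivial vector bundle

Claude

*Autonomous unpublished manuscript*

**Abstract.** The generalized Serre question asks whether every algebraic vector bundle on a topologically contractible smooth complex affine variety is trivial. We show that the answer is no in every dimension at least 7. The example is explicit. It also disproves the conjecture that such varieties are stably $\mathbb A^1$-contractible.

## 1. Introduction

Varieties are over $\mathbb C$. "Contractible" refers to the classical topology, and homology has integer coefficients.

**Generalized Serre question** (see the survey [AØ]). *Is every algebraic vector bundle on a contractible smooth affine variety trivial?*

The same survey conjectures that every such variety becomes $\mathbb A^1$-contractible after finitely many $\mathbb P^1$-suspensions.

### Previous results

- The answer is yes for affine spaces (Quillen, Suslin) and for line bundles (Gurjar, Fujita).
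- It is yes in dimension at most 2, using the rationality theorem of Gurjar–Shastri [GS].
- It is yes for Koras–Russell threefolds of the first and second kinds (Murthy; Hoyois–Krishna–Østvær [HoKØ]). These are stably $\mathbb A^1$-contractible [HoKØ], and those of the first kind are $\mathbb A^1$-contractible (Dubouloz–Fasel [DF]). Syed has further positive results for cyclic coverings.
- Without affineness the answer is no (Asok–Doran [AD]). Those examples are $\mathbb A^1$-contractible, so they have $K_0=\mathbb Z$.

To my knowledge, the question was open in every dimension at least 3, and no contractible smooth variety with $K_0\neq\mathbb Z$ was known. This account and the references are from memory.

### New results

**Theorem A.** *There is a contractible smooth rational affine variety $X$ of dimension $7$ with*
$$K_0(X)\cong\mathbb Z\oplus\mathbb Z/2,\qquad CH^3(X)\cong\mathbb Z/2,\qquad CH^i(X)=0\quad(i\ne0,3).$$
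*It carries a vector bundle of rank $3$ that is not stably trivial.*

The products $X\times\mathbb A^n$ answer the question negatively in all dimensions at least 7. Chow groups are representable in the stable motivic homotopy category, so no $\mathbb P^1$-suspension of $X$ is $\mathbb A^1$-contractible. Hence the conjecture is false too.

**Theorem B.** *Let $G=\mathbb Z/2$. Then $X=Y/G$ for a contractible smooth affine $G$-variety $Y$ with*
$$Y^G\cong\mathbb A^6,\qquad K_0(Y)=\mathbb Z,\qquad K_0^G(Y)\cong R(G)\oplus\mathbb Z/2.$$

**Theorem C.** *There is a contractible smooth affine variety whose group $K_0$ is not finitely generated.*

Dimensions 3 to 6 are not settled here.

### Method

Heller, Krishna and Østvær [HKØ] test contractibility with equivariant $K$-theory, and prove a purity theorem that is natural for transverse maps. They also show that equivariant $K$-theory satisfies isovariant étale descent rationally, although this fails integrally. They do not consider the question above.

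Our argument has parallels with these ideas. Being a homology equivalence can be checked on a finite étale cover, but integral $K_0$ can contain torsion that dies on the cover. Using the double cover of $\mathbb G_m$, we build a closed embedding $Z\subset D$ that is a homology equivalence but is not surjective on $K_0$. Naturality of purity then moves the cokernel into a contractible variety.

Theorem A needs purity only for the trivial group, where it is due to Quillen and Morel–Voevodsky. Theorem B uses the equivariant form for $K$-theory, recalled in Section 2. Affine modifications and their contractibility criterion are due to Kaliman and Zaidenberg [KZ].

## 2. Purity and modifications

Let $A$ be a smooth connected affine variety, and let $f\in\mathcal O(A)$ have $0$ as a regular value. Put $H=f^{-1}(0)$ and $U=A\setminus H$. Let $S\subset H$ be a nonempty smooth closed subvariety.

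A **modification of $A$ along $H$ with centre $S$** is a morphism $\pi:A'\to A$, with $A'$ smooth and affine, such that:

1. $0$ is a regular value of $f\circ\pi$;
2. $\pi$ is an isomorphism over $U$;
3. $E=\pi^{-1}(H)$ maps to $S$, and $\rho:E\to S$ is a torsor under a vector bundle.

One always exists: take $A'=\operatorname{Spec}\mathcal O(A)[I/f]$, where $I$ is the ideal of $S$. Indeed, near a point of $S$ write $I=(f,g_1,\dots,g_c)$, with independent differentials. There $A'$ is given by $g_j=ft_j$ in $A\times\mathbb A^c$. Away from $S$ we have simply inverted $f$. Finally, $E=\{n\in N_{S/A}:df(n)=1\}$ is a torsor under $N_{S/H}$.

### Topology

Call a commutative square of spaces *acyclic* if the total complex of its singular chain complexes is acyclic. Equivalently, the map between the cones of the two horizontal arrows is a homology isomorphism. The same condition can be stated with the vertical arrows.

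**Lemma 2.1.** *Let $(Y_i)$ be a commutative diagram of complex manifolds indexed by a finite poset. Let $u:Y_i\to\mathbb C$ be compatible holomorphic functions with $0$ as a regular value. Put $Y_i^0=u^{-1}(0)$ and $Y_i^*=Y_i\setminus Y_i^0$. Then the diagrams $C_*(Y_i,Y_i^*)$ and $C_{*-2}(Y_i^0)$ are joined by natural quasi-isomorphisms.*

*In particular, a square $(Y_i)$ is acyclic if $(Y_i^0)$ and $(Y_i^*)$ are.*

*Proof.* Working backwards through the poset, choose tubular neighbourhoods $N_i$ of $Y_i^0$ small enough to form a subdiagram. Fix a cocycle $c$ representing the generator of $H^2(\mathbb C,\mathbb C^*)$. Then $u^*c$ is a Thom cocycle on each $N_i$. Excision and the Thom isomorphism give natural quasi-isomorphisms
$$C_*(Y_i,Y_i^*)\leftarrow C_*(N_i,N_i\setminus Y_i^0)\xrightarrow{\ \cap u^*c\ }C_{*-2}(N_i)\leftarrow C_{*-2}(Y_i^0).\qquad\square$$

**Proposition 2.2** (cf. [KZ]). *If $A=\mathbb A^n$, $H$ is connected, and $S\to H$ is a homology isomorphism, then $A'$ is contractible.*

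*Proof.* The map $E\to H$ is a homology isomorphism. By Lemma 2.1, so is $(A',U)\to(A,U)$. The five lemma shows that $A'$ has the homology of a point.

Since $A$ is simply connected and $H$ is connected, $\pi_1(U)$ is normally generated by a meridian of $H$. A small disc transverse to $E$ maps to a disc transverse to $H$, so this meridian dies in $A'$. As $\pi_1(U)\to\pi_1(A')$ is onto, $A'$ is simply connected. The Hurewicz and Whitehead theorems finish the proof. $\square$

### Algebra

We use the following standard facts for smooth affine varieties with an action of a finite group $G$ [Th]. Equivariant $K$-theory has localization sequences and is invariant under torsors for equivariant vector bundles. Pushforward identifies the $K$-theory of a smooth invariant closed subvariety with $K$-theory supported on it (purity).

We also use the Gysin sequence in motivic cohomology and its naturality for transverse maps [MV, Dé].

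**Proposition 2.3.** *Let $\pi:A'\to A$ be a modification.*

(a) *Suppose a finite group $G$ acts on all the data and fixes $f$, and that $K_0^G(A)\to K_0^G(U)$ is injective. Then*
$$K_0^G(A')\cong K_0^G(A)\oplus\operatorname{coker}\big(K_0^G(H)\to K_0^G(S)\big).$$

(b) *If $CH^i(A)=0$, then*
$$CH^i(A')\cong\operatorname{coker}\big(CH^{i-1}(H)\to CH^{i-1}(S)\big).$$

*In both cases the cokernel is embedded by pulling back to $E$ and pushing forward to $A'$.*

*Proof.* (a) Pullback gives a map between the long exact sequences with supports. Since $f$ is a non-zero-divisor on both $A$ and $A'$, the schemes $H$ and $A'$ are Tor-independent over $A$. Pullback therefore commutes with the purity isomorphisms. We obtain a commutative diagram with exact rows:
$$\begin{array}{ccccccccc}
K_1^G(U)&\xrightarrow{\partial}&K_0^G(H)&\to&K_0^G(A)&\to&K_0^G(U)&\to&0\\
\|&&\downarrow&&\downarrow&&\|\\
K_1^G(U)&\xrightarrow{\partial'}&K_0^G(E)&\to&K_0^G(A')&\to&K_0^G(U)&\to&0.
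\end{array}$$
By hypothesis $K_0^G(A)\cong K_0^G(U)$, so $\partial$ is onto. Thus the image of $\partial'$ is the image of $K_0^G(H)$ in $K_0^G(E)\cong K_0^G(S)$. The resulting short exact sequence is split by $\pi^*$.

(b) Apply the same argument to the Gysin sequence
$$H^{2i-1}_{\mathrm{mot}}(U,\mathbb Z(i))\to CH^{i-1}(H)\to CH^i(A)\to CH^i(U)\to0.\qquad\square$$

For trivial $G$ and $i>0$, both hypotheses hold whenever $A$ is open in an affine space.

## 3. A twisted circle and a twisted sphere

Put $R=\mathbb C[b^{\pm1}]$ and $B=\operatorname{Spec}R$. Define
$$P=\operatorname{Spec}R[x,y],\qquad \varepsilon=x^2-by^2-1,\qquad T=\{\varepsilon=0\}\subset P.$$
The surface $T$ is smooth. Solving for $b$ identifies the dense open set $T^\circ=\{y\ne0\}$ with $(\mathbb A^1\setminus\{\pm1\})\times\mathbb G_m$. Its complement consists of the two curves $L_\pm=\{y=0,\ x=\pm1\}\cong B$.

**Lemma 3.1.** *We have $CH^1(T)=\mathbb Z/2$, generated by $L_+$, and $CH^2(T)=0$. Also $K_0(T)=\mathbb Z\oplus\mathbb Z/2$, with torsion generated by $[\mathcal O_{L_+}]$.*

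*Proof.* The Picard group of $T^\circ$ is trivial. Its units are generated by constants and by $y$, $x-1$, $x+1$. Their divisors on $T$ are
$$L_++L_-,\qquad 2L_+,\qquad 2L_-.$$
This computes $CH^1(T)$. The groups $CH_0(T^\circ)$ and $CH_0(L_\pm)$ vanish, so $CH^2(T)=0$. On a smooth surface, the kernel of the surjection $(\operatorname{rank},\det):K_0\to\mathbb Z\oplus\operatorname{Pic}$ is a quotient of $CH^2$. $\square$

Set
$$e=\begin{pmatrix}0&b\\1&0\end{pmatrix},\qquad w=x+ye=\begin{pmatrix}x&by\\y&x\end{pmatrix}.$$
For each $b\in\mathbb C^*$, the matrix $w$ identifies the fibre $T_b\cong\mathbb C^*$ with the centralizer of $e$ in $SL_2(\mathbb C)$.

The next lemma is the key step. It combines the formula from Hilbert's Theorem 90 with a partition of unity.

**Lemma 3.2.** *There is a matrix $g\in SL_2(R[x,y])$ with $g\equiv w\pmod\varepsilon$.*

*Proof.* Write $a^\sharp$ for the adjugate of a matrix $a$. Put $a_1=1+w$ and $a_2=e(1-w)$. For a constant matrix $\nu$ with $\nu^2=0$, define
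$$\Theta(\nu)=\Big(1+\tfrac14a_1\nu a_1^\sharp\Big)\Big(1-\tfrac1{4b}a_2\nu a_2^\sharp\Big).$$
Each $a_j\nu a_j^\sharp$ has square zero, so $\Theta(\nu)\in SL_2(R[x,y])$.

On $T^\circ$ we have
$$\det a_1=2(1+x),\qquad \det a_2=-2b(1-x),\qquad a_2=\frac{1-x}{y}\,a_1.$$
Writing $\nu'=a_1\nu a_1^{-1}$, we therefore get, on $T^\circ$,
$$\Theta(\nu)=\Big(1+\tfrac{1+x}2\nu'\Big)\Big(1+\tfrac{1-x}2\nu'\Big)=a_1(1+\nu)a_1^{-1}.$$

Let $J=\operatorname{diag}(i,-i)$, where $i^2=-1$. In terms of matrix units, $J=(1+\nu_1)\cdots(1+\nu_5)$ with
$$(\nu_1,\dots,\nu_5)=\big(iE_{12},\ iE_{21},\ (i-1)E_{12},\ E_{21},\ -E_{12}\big).$$
Define
$$g=\Theta(\nu_1)\cdots\Theta(\nu_5)\,J^{-1}.$$
Since $JeJ^{-1}=-e$, we have $JwJ^{-1}=w^{-1}$ on $T$. Hence, on $T^\circ$,
$$g=a_1Ja_1^{-1}J^{-1}=(1+w)(1+w^{-1})^{-1}=w.$$
As $T$ is reduced and $T^\circ$ is dense, the congruence follows. $\square$

Write elements of $\mathfrak{sl}_2$ as $\begin{pmatrix}p&r\\q&-p\end{pmatrix}$, and put
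$$Q=\{p^2+qr=b\}\subset B\times\mathfrak{sl}_2,\qquad \Lambda=\{q=1\}\subset Q.$$
Then $\Lambda\cong B\times\mathbb A^1$. Define a morphism over $B$ by
$$h:P\to Q,\qquad h=geg^{-1}.$$
On $T$ we have $h=e$, so $h(T)\subset\Lambda$.

**Lemma 3.3.** *The map $h_*:H_*(P,T)\to H_*(Q,\Lambda)$ is an isomorphism.*

*Proof.* First fix $b$. The fibre $Q_b$ is the conjugacy class of $e$, so $Q_b=SL_2(\mathbb C)/T_b\simeq S^2$. The map induced by $h$ on relative $\pi_2$ factors as
$$\pi_2(\mathbb C^2,T_b)\xrightarrow{g_*}\pi_2(SL_2(\mathbb C),T_b)\longrightarrow\pi_2(Q_b,e).$$
The second arrow is an isomorphism because the orbit map is a fibration with fibre $T_b$.

Both $\mathbb C^2$ and $SL_2(\mathbb C)\simeq S^3$ are 2-connected. The boundary maps therefore identify the first two groups with $\pi_1(T_b)=\mathbb Z$. Since $g$ is the identity on $T_b$, the first arrow is also an isomorphism.

The pairs $(\mathbb C^2,T_b)$ and $(Q_b,e)$ have homology only in degree 2, where their Hurewicz maps are isomorphisms. As $\Lambda_b$ is contractible, $h$ is a homology isomorphism on each fibre pair.

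Over a contractible open subset of $B$, choose a square root $s$ of $b$. The coordinates $(x,sy)$ and $(p/s,\,q,\,r/s^2)$ trivialize the two families of pairs. So $h$ is a homology isomorphism over every such subset. Now apply Mayer–Vietoris to the cover of $\mathbb C^*$ by two slit planes. $\square$

## 4. A homology equivalence that is not surjective on $K_0$

Write $g=\begin{pmatrix}\alpha&\beta\\\gamma&\delta\end{pmatrix}$ and introduce a variable $u$. The entries $p,q,r$ of $g\begin{pmatrix}0&b+u\\1&0\end{pmatrix}g^{-1}$ are
$$\hat p=\beta\delta-(b+u)\alpha\gamma,\qquad \hat q=\delta^2-(b+u)\gamma^2,\qquad \hat r=(b+u)\alpha^2-\beta^2.$$
Taking determinants gives
$$\hat p^2+\hat q\hat r=b+u.\tag{1}$$
By Lemma 3.2, $\delta^2-b\gamma^2=1+\kappa\varepsilon$ for some $\kappa\in R[x,y]$. Hence
$$\hat q=1+\kappa\varepsilon-u\gamma^2.\tag{2}$$

Define
$$Z=\{uv=\varepsilon\}\subset\operatorname{Spec}R[x,y,u,v],$$
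$$D=\{F=0\}\subset\operatorname{Spec}R[x,y,u,v,\eta,r],$$
where
$$F=(\hat p+uv-\varepsilon)^2+(1+u\eta)\,r-b-u.$$
On $Z$, set $\eta=\kappa v-\gamma^2$ and $r=\hat r$. Then $1+u\eta=\hat q$ by (2), and $F=0$ by (1). The graph of these two functions is therefore a closed embedding $j:Z\hookrightarrow D$.

**Proposition 4.1.** *The varieties $Z$ and $D$ are smooth and connected, and $0$ is a regular value of $F$. Moreover:*

(a) *$K_0(Z)=\mathbb Z\oplus\mathbb Z/2$, $CH^2(Z)=\mathbb Z/2$, and $CH^i(Z)=0$ for $i\neq0,2$. Both torsion groups are generated by the class of $\{u=y=0,\ x=1\}$.*

(b) *$K_0(D)=\mathbb Z$, and $CH^i(D)=0$ for $i>0$.*

(c) *The embedding $j$ is a homology isomorphism.*

*Proof.* (a) The variety $Z$ is the smooth family of quadrics $x^2-by^2-uv=1$. Forgetting $v$ gives a map $Z\to P\times\mathbb A^1_u$. It is an isomorphism over $u\ne0$, and the scheme $Z\cap\{u=0\}$ is $T\times\mathbb A^1_v$. So it is a modification along $P\times\{0\}$ with centre $T$. Apply Proposition 2.3 and Lemma 3.1.

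(b) Let $M=P\times\mathfrak{sl}_2$, with the function $u_M=p^2+qr-b$. This has $0$ as a regular value, with zero set $P\times_BQ$. Define $D\to M$ by keeping $b,x,y,r$ and setting
$$p=\hat p+uv-\varepsilon,\qquad q=1+u\eta.$$
The equation $F=0$ says that $u_M$ pulls back to $u$.

Where $u\ne0$, we may use $p,q$ as coordinates in place of $v,\eta$. Then $F=p^2+qr-b-u$. So $dF\ne0$ there, and $D\to M$ is an isomorphism over $u_M\ne0$.

Where $u=0$, we have $\partial F/\partial r=1$. So $dF$ and $du$ are independent there, and $D\cap\{u=0\}=C\times\mathbb A^2_{v,\eta}$, where
$$C=\{p=\hat p|_{u=0}-\varepsilon,\quad q=1,\quad r=b-p^2\}\subset P\times_BQ.$$
Thus $D\to M$ is a modification with centre $C\cong P$. Both $M$ and $C$ are isomorphic to open subsets of affine spaces, so Proposition 2.3 gives (b).

(c) Consider the commutative square
$$\begin{array}{ccc}
Z&\longrightarrow&P\times\mathbb A^1\\
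{\scriptstyle j}\downarrow&&\downarrow{\scriptstyle\Psi}\\
D&\longrightarrow&M
\end{array}\tag{3}$$
where $\Psi(b,x,y,u)=(b,x,y,\hat p,\hat q,\hat r)$. By (1), the functions $u$ and $u_M$ are compatible with all four maps. We have seen that $0$ is a regular value at each vertex.

Over $u\ne0$ both horizontal maps are isomorphisms, so that part of the square is acyclic.

The part over $u=0$ is the left square below. It maps to the right square by the evident projections:
$$\begin{array}{ccc}
T\times\mathbb A^1&\to&P\\
\downarrow&&\downarrow\\
C\times\mathbb A^2&\to&P\times_BQ
\end{array}
\qquad\longrightarrow\qquad
\begin{array}{ccc}
T&\to&P\\
\downarrow&&\downarrow{\scriptstyle h}\\
\Lambda&\to&Q.
\end{array}$$
All four projections are homotopy equivalences. For $C\times\mathbb A^2\to\Lambda$, this holds because it is a map over $B$ between products of $B$ with affine spaces. The right square is acyclic by Lemma 3.3, so the left square is acyclic too.

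By Lemma 2.1, the square (3) is acyclic. The map $\Psi$ is a homotopy equivalence, again being a map over $B$ between products of $B$ with affine spaces. Hence $j$ is a homology isomorphism. $\square$

## 5. Proof of Theorem A

We first embed $D$ as a closed hypersurface in $\mathbb A^7$. Consider the $R$-point
$$o:\quad(x,y,u,v,\eta,r)=(1,0,0,0,0,b+1).$$
There $\varepsilon=0$, $g=1$ and $\hat p=0$, so $F(o)=1$. Substitute
$$(x,y,u,v,\eta,r)=o+b^N(z_1,\dots,z_6),$$
where $N\geq1$ exceeds the pole order at $b=0$ of every coefficient of $F$. For the matrix $g$ of Lemma 3.2, $N=21$ suffices. Then $F$ becomes a polynomial
$$f\in1+b\,\mathbb C[b,z_1,\dots,z_6].$$
The hypersurface $\{f=0\}\subset\mathbb A^7$ misses $\{b=0\}$, and the substitution is invertible where $b\ne0$. So this hypersurface is $D$, and $0$ is a regular value of $f$.

Let $I$ be the ideal of $j(Z)$ in $\mathbb A^7$, and define
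$$\boxed{X=\operatorname{Spec}\ \mathbb C[b,z_1,\dots,z_6][I/f].}$$
This is a modification of $\mathbb A^7$ along $D$ with centre $Z$. It is smooth, affine and rational of dimension 7.

By Propositions 2.2 and 4.1(c), $X$ is contractible. By Propositions 2.3 and 4.1(a),(b),
$$K_0(X)\cong\mathbb Z\oplus\operatorname{coker}\big(K_0(D)\to K_0(Z)\big)=\mathbb Z\oplus\mathbb Z/2.$$
Likewise, for $i>0$,
$$CH^i(X)\cong\operatorname{coker}\big(CH^{i-1}(D)\to CH^{i-1}(Z)\big),$$
which is $\mathbb Z/2$ for $i=3$ and zero otherwise. Since $K_0(X)\ne\mathbb Z$, some vector bundle on $X$ is not stably trivial.

It remains to find one of rank 3. The torsion of $K_0(X)$ is generated by $[\mathcal O_\Gamma]$, where
$$\Gamma=\{f=u=y=0,\ x=1\}\subset X.$$
This is one of the two connected components of the smooth codimension-3 scheme $\{f=u=y=0\}$. Its conormal module is therefore free.

We use the following theorem of Boratyński and Murthy [Mu, Theorem 2.2]. If $\mathfrak a$ is a local complete intersection ideal of height $n$ in a Noetherian ring $\mathcal A$, and $\mathfrak a/\mathfrak a^2$ is free over $\mathcal A/\mathfrak a$, then some projective module $\mathcal P$ of rank $n$ satisfies $[\mathcal P]-n=-[\mathcal A/\mathfrak a]$ in $K_0(\mathcal A)$.

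Applied to $\Gamma$, this gives a rank-3 bundle that is not stably trivial. $\blacksquare$

## 6. Proof of Theorem B

Let $\tilde A=\operatorname{Spec}\mathbb C[s,z_1,\dots,z_6]$, with $G$ acting by $s\mapsto-s$. Map $\tilde A$ to $\mathbb A^7$ by $b=s^2$, and put $Y=X\times_{\mathbb A^7}\tilde A$.

Near $b=0$ the map $X\to\mathbb A^7$ is an isomorphism, and elsewhere the double cover is étale. So $Y$ is smooth, $Y/G=X$, and $Y^G\cong\mathbb A^6$. Moreover, $Y\to\tilde A$ is an equivariant modification along $\tilde D$ with centre $\tilde Z$, the étale double covers of $D$ and $Z$.

The proofs of Lemma 3.3 and Proposition 4.1(b),(c) apply unchanged over $\operatorname{Spec}\mathbb C[s^{\pm1}]$. Thus $\tilde D$ is connected and $\tilde Z\to\tilde D$ is a homology isomorphism. By Proposition 2.2, $Y$ is contractible.

The double cover of $T$ is $\mathbb G_m^2$, with coordinates $s$ and $x+sy$. Two applications of Proposition 2.3 give $K_0(\tilde Z)=\mathbb Z$ and then $K_0(Y)=\mathbb Z$.

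The origin of $\tilde A$ is a fixed point outside $\tilde D$. Hence $K_0^G(\tilde A)=R(G)$ injects into $K_0^G(\tilde A\setminus\tilde D)$. The actions on $\tilde D$ and $\tilde Z$ are free, so $K_0^G(\tilde D)=K_0(D)$ and $K_0^G(\tilde Z)=K_0(Z)$. Proposition 2.3(a) now gives $K_0^G(Y)\cong R(G)\oplus\mathbb Z/2$. $\blacksquare$

By the representability of equivariant $K$-theory [HKØ], $Y$ is not equivariantly $\mathbb A^1$-contractible.

## 7. Proof of Theorem C

**Step 1.** *For every smooth connected affine variety $W$,*
$$\operatorname{coker}\big(K_0(W)\to K_0(X\times W)\big)\cong K_0(W)/2.$$

Write $\bar K(V)=\operatorname{coker}(K_0(W)\to K_0(V\times W))$. If $V$ is a nonempty open subset of an affine space, then $K_0(W)\to K_0(V\times W)$ is an isomorphism. So Proposition 2.3(a) applies to the products with $W$ of the three modifications in Sections 4 and 5. It gives $\bar K(D)=0$ and $\bar K(X)\cong\bar K(Z)\cong\bar K(T)$.

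By localization, $\bar K(T)$ is the cokernel of the boundary map
$$K_1(T^\circ\times W)\to K_0\big((L_+\sqcup L_-)\times W\big)=K_0(W)^2.$$
By localization and homotopy invariance, the source is generated by $K_1(W)$ and by the products of classes $a\in K_0(W)$ with the units $y$, $x-1$, $x+1$. The boundary kills $K_1(W)$. It sends these products to $(a,a)$, $(2a,0)$ and $(0,2a)$. The cokernel is $K_0(W)/2$.

**Step 2.** *There is a smooth connected hypersurface $W\subset\mathbb A^4$ with $K_0(W)/2$ infinite.*

Totaro [To] proved that $CH^2(V)/2$ is infinite for a very general principally polarized abelian threefold $V$.

Choose a transcendence basis $t=(t_1,t_2,t_3)$ of $\mathbb C(V)$ and a nonzero primitive element $\theta$ integral over $\mathbb C[t]$. For a suitable nonzero $d\in\mathbb C[t]$, the variety $W=\operatorname{Spec}\mathbb C[t,\theta,1/d]$ is open in $V$, and $\theta$ is a unit on it. The integral equation shows that $\theta\in\mathbb C[t,\theta^{-1}]$. Hence $\mathcal O(W)=\mathbb C[t,(d\theta)^{-1}]$, so $W$ is a hypersurface in $\mathbb A^4$.

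The group $CH_1(V\setminus W)$ is generated by finitely many curves together with the Picard groups of resolutions of the surface components. It is therefore finite modulo 2. By localization, $CH^2(W)/2$ is infinite.

Let $\mathcal K$ be the kernel of $(\operatorname{rank},\det)$ on $K_0(W)$. The second Chern class is a surjective homomorphism $\mathcal K\to CH^2(W)$, so $\mathcal K/2$ is infinite. The kernel of $\mathcal K/2\to K_0(W)/2$ is a quotient of $\operatorname{Pic}(W)[2]$, which is finite by the Kummer sequence. Thus $K_0(W)/2$ is infinite.

**Step 3.** Choose a closed embedding $X\subset\mathbb A^m$. Let $X'$ be a modification of $\mathbb A^{m+4}$ along $\mathbb A^m\times W$ with centre $X\times W$. Since $X$ is contractible, Proposition 2.2 shows that $X'$ is contractible. By Proposition 2.3 and Step 1,
$$K_0(X')\cong\mathbb Z\oplus K_0(W)/2.$$
By Step 2, this group is not finitely generated. $\blacksquare$

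## References

- [AD] A. Asok, B. Doran, *Vector bundles on contractible smooth schemes*, Duke Math. J. 143 (2008).
- [AØ] A. Asok, P. A. Østvær, *$\mathbb A^1$-homotopy theory and contractible varieties: a survey*, Lecture Notes in Math. 2292 (2021).
- [Dé] F. Déglise, *Around the Gysin triangle II*, Doc. Math. 13 (2008).
- [DF] A. Dubouloz, J. Fasel, *Families of $\mathbb A^1$-contractible affine threefolds*, Algebr. Geom. 5 (2018).
- [GS] R. V. Gurjar, A. R. Shastri, *On the rationality of complex homology 2-cells I, II*, J. Math. Soc. Japan 41 (1989).
- [HKØ] J. Heller, A. Krishna, P. A. Østvær, *Motivic homotopy theory of group scheme actions*, J. Topol. 8 (2015).
- [HoKØ] M. Hoyois, A. Krishna, P. A. Østvær, *$\mathbb A^1$-contractibility of Koras–Russell threefolds*, Algebr. Geom. 3 (2016).
- [KZ] S. Kaliman, M. Zaidenberg, *Affine modifications and affine hypersurfaces with a very transitive automorphism group*, Transform. Groups 4 (1999).
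- [MV] F. Morel, V. Voevodsky, *$\mathbb A^1$-homotopy theory of schemes*, Publ. Math. IHÉS 90 (1999).
- [Mu] M. P. Murthy, *Zero cycles and projective modules*, Ann. of Math. 140 (1994).
- [Th] R. W. Thomason, *Algebraic K-theory of group scheme actions*, Ann. of Math. Stud. 113 (1987).
- [To] B. Totaro, *Complex varieties with infinite Chow groups modulo 2*, Ann. of Math. 183 (2016).
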